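\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\nspace}{\mathrm{NSPACE}}
\newcommand{\Tab}{\mathrm{Tab}}
\newcommand{\twnfa}{\textsc{2nfa}}
\newcommand{\twnfas}{\textsc{2nfa}s}
\newcommand{\SubSize}{\mbox{\normalfont\textsc{Size}}}
\newcommand{\SubTable}{\mbox{\normalfont\textsc{Table}}}
\newcommand{\SubMarker}{\mbox{\normalfont\textsc{Marker}}}
\newcommand{\SubCross}{\mbox{\normalfont\textsc{Cross}}}

\begin{document}
\title{Nondeterministic Sublogarithmic Space\\ Is Closed Under Complement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}\small\noindent
\textbf{Abstract.}
Immerman and Szelepcs\'enyi proved that nondeterministic space is closed
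under complement for bounds $s(n)\ge\log n$. The case of smaller bounds has
been open since 1988. We show that, for $\log\log n\le s(n)\le\log n$, the
complement of each language in $\nspace(s)$ belongs to
$\nspace(s^{1/3}\log^{2/3}n)$. Hence the class $\nspace(o(\log n))$ is closed
under complement. The machines are ordinary Turing machines, bounded in space
on all computations. They have no pebble, no advice and no access to the
position of the input head, and $s$ need not be constructible.

The result follows from a simulation of unrestricted two-way nondeterministic
automata. For every $r$, an automaton with $h$ states can be made
self-verifying on all inputs of length up to $(hr)^{r^3}$ with
$(hr)^{O(r^2)}$ states. In particular, complementation is subexponential on
inputs of length up to $2^h$, although it is exponential on inputs of
unbounded length.

\medskip\noindent
\textbf{Keywords:} sublogarithmic space, inductive counting, two-way automata,
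descriptional complexity
\end{quotation}

\section{Introduction}

The inductive counting method of Immerman and
Szelepcs\'enyi~\cite{Imm88,Sze88} complements a nondeterministic machine
within its own space bound $s(n)$, provided that $s(n)\ge\log n$. The
hypothesis is needed because the simulator leaves an input position to check a
computation path, and must then come back. A machine with $o(\log n)$ space
cannot write the position down. Such machines nevertheless accept nonregular
languages, starting from space $\log\log n$~\cite{SHL65}. Whether
nondeterministic machines can be complemented in this range is a longstanding
question~\cite{Gef93,LR93,Sze94}.

For deterministic machines the answer is positive, by a theorem of
Sipser~\cite{Sip80}. For alternating machines the situation differs sharply
from that above $\log n$. The alternation hierarchy is infinite, and its levels
from the second one on are not closed under
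complement~\cite{Gef93,BGR93,Gef94,LR96}. In the nondeterministic case, closure
is known for bounded languages (see~\cite{Sze94,LR96}) and for a nonuniform
model, branching programs of restricted width~\cite{DH96}. For general
languages, to our knowledge, no bound better than $O(\log n)$ was known even
for the complements of languages in $\nspace(\log\log n)$.

\medskip
The same difficulty arises for two-way nondeterministic finite automata
(\twnfas), where it is tied to the determinization problem of Sakoda and
Sipser~\cite{SS78}. Geffert, Mereghetti, and Pighizzini~\cite{GMP07}
complemented unary \twnfas\ with polynomially many states. Geffert, Guillon,
and Pighizzini~\cite{GGP11} did so over every alphabet for automata whose
nondeterministic choices are confined to the endmarkers, which can always be
found again. They asked whether their results extend to less restricted
nondeterminism. Guillon, Prigioniero, and Taheri~\cite{GPT26} obtained a
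polynomial bound for all \twnfas\ by allowing the simulator to annotate its
input. Without such help, a recent preprint of OpenAI~\cite{OAI26a} shows that
complementing an $h$-state \twnfa\ can require $2^{\Omega(h)}$ states. A
companion preprint~\cite{OAI26b} gives an exponential bound for
determinization.

These lower bounds do not limit the length of the inputs. For space complexity
the length matters, since the simulator is granted more memory on longer
inputs. On inputs of length at most $n$, inductive counting gives $(hn)^{O(1)}$
states, and Vardi's construction~\cite{Var89} gives $2^{O(h)}$. To remain in
sublogarithmic space one needs $n^{o(1)}$ states whenever $h=n^{o(1)}$.

\medskip
In this paper we obtain such a bound. We prove the following:
\begin{itemize}
\item For every $r\ge1$, each $h$-state \twnfa\ can be simulated on all inputs
  of length at most $(hr)^{r^3}$ by a self-verifying automaton with
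  $(hr)^{O(r^2)}$ states. The alphabet, the head movement and the use of
  nondeterminism are unrestricted.
\item If $\log\log n\le s(n)\le\log n$, then the complement of each language
  in $\nspace(s)$ belongs to $\nspace(s^{1/3}\log^{2/3}n)$.
\item The classes $\nspace(o(\log n))$ and
  $\bigcup_{0<\varepsilon<1}\nspace(\log^{1-\varepsilon}n)$ are closed under
  complement.
\end{itemize}
This settles the question for sublogarithmic space as a whole. It does not
settle whether an individual class such as $\nspace(\log\log n)$ is closed.

The simulation starts from a register of $T$ bits that counts head moves modulo
$2^T$. With its help, inductive counting can evaluate a block of length $2^T$
using only about $\sqrt{T\log h}$ further bits. We would like to regard the
blocks as the letters of a shorter input, and repeat. A new register for each
repetition would cost $\log n$ bits in total, so all repetitions must share one
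register. Each of them finds it filled with data of the next one, and must give
it back unchanged, as in the catalytic computations of Buhrman et
al.~\cite{BCKLS14}.

The boundaries of the new letters must therefore be independent of the
register. We derive them from the computation graph, by marking positions at
which reachability over a long range changes. Such positions are sparse, and
each can be found again from a short description. Where they are absent, the
graph is regular enough to be crossed by following one vertex at a time. This
alternative is similar in spirit to Simon's factorization
forests~\cite{Sim90}, but the only earlier result used in the proof is the
Immerman--Szelepcs\'enyi theorem.

\medskip
Section~\ref{s:prel} fixes the notation. Section~\ref{s:table} shows how to
evaluate blocks with the shared register. The marked positions are defined and
located in Section~\ref{s:marker}, and the gaps between them are treated in
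Section~\ref{s:gap}. The main results are in Section~\ref{s:aut}, for automata,
and in Section~\ref{s:space}, for Turing machines. Section~\ref{s:concl} lists
some remaining questions.

\section{Preliminaries}\label{s:prel}

Logarithms are binary. A \twnfa\ has a two-way read-only input enclosed between
two endmarkers. It starts on the left endmarker and accepts if some computation
reaches a final state. Let $\mathcal A$ be a \twnfa. A second \twnfa, with
accepting and rejecting states, is a \emph{self-verifying simulator of
$\mathcal A$ up to length $n$} if no computation of it ever answers differently
from $\mathcal A$, and on each input of length at most $n$ some computation
answers. As in~\cite{GGP11}, the other computations may abort or run forever.

Our Turing machines have the same kind of input tape and an initially empty
worktape. The class $\nspace(s)$ consists of the languages accepted by
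nondeterministic machines that use $O(s(n))$ work cells in \emph{every}
computation on \emph{every} input of length $n$. This is usually called the
strong space measure. The class $\nspace(o(\log n))$ is the union of the
classes $\nspace(s)$ with $s(n)=o(\log n)$.

All our \emph{subroutines} are nondeterministic and self-verifying: at least
one computation returns, and every computation that returns has the specified
result. Memory bounds refer to all computations. Such subroutines can be
composed as if they were deterministic. We use inductive counting in the
following form.

\begin{lemma}[\cite{Imm88,Sze88}]\label{l:is}
If a subroutine decides the edges of a directed graph on $v$ vertices, then
reachability in this graph is decided by a subroutine that stores $O(\log v)$
additional bits.
\end{lemma}

A \emph{strip} $G$ of width $h\ge2$ and length $N\ge1$ has \emph{cuts}
$0,\ldots,N$, each carrying $h$ vertices, and \emph{slices} $1,\ldots,N$. Slice
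$y$ is an arbitrary set of directed edges on the $2h$ vertices of the cuts
$y-1$ and $y$. For $x\le z$, the graph $G[x,z]$ has the vertices of the cuts
$x,\ldots,z$ and the edges of the slices $x+1,\ldots,z$. The length of the
interval $[x,z]$ is $z-x$. We write $u\to v$ if there is a path, possibly
empty, from $u$ to $v$. Following Shepherdson~\cite{She59}, we summarize an
interval by its \emph{table}
\[
\Tab[x,z]=\{(u,v)\mid u,v\mbox{ lie on the cuts }x,z,\mbox{ and }u\to v
\mbox{ in }G[x,z]\}.
\]
By splitting a path at its visits to the cuts in question, we get:

\begin{lemma}\label{l:comp}
Let $x_0\le x_1\le\cdots\le x_m$, with $m\ge1$. On the vertices of these cuts,
reachability in $G[x_0,x_m]$ is the transitive closure of the union of the
tables $\Tab[x_{i-1},x_i]$.
\end{lemma}

If $C$ is a set of cuts containing $0$ and $N$, the \emph{contraction} $G/C$ is
the strip whose cuts are the points of $C$ and whose slices are the tables
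between consecutive points. It has width $h$, and by Lemma~\ref{l:comp} it
preserves reachability between the remaining vertices.

\section{The shared register and the subroutine \SubTable}\label{s:table}

Fix $h\ge2$ and $r\ge1$, and put
\[
\lambda=\lceil\log(hr)\rceil,\qquad t=16r\lambda,\qquad T=rt+8 .
\]
Note that $\log T=O(\lambda)$. The simulator knows these parameters and has one
register $R$ of $T$ bits. Until Section~\ref{s:aut}, memory bounds do not
include $R$.

A strip is \emph{accessible with $b$ bits} if its cuts are represented by
positions of the input head, and the following operations are performed by
subroutines using $b$ bits:
\begin{itemize}
\item test whether the current cut is the first one or the last one;
\item move to the next or to the previous cut;
\item test whether a given edge is in the next slice, and return to the current
  cut.
\end{itemize}
These subroutines may use $R$, but they must work for \emph{every} initial
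content of $R$, and they must restore it.

In Sections~\ref{s:table}--\ref{s:gap} we fix a strip $G$ of width $h$ and
length $N$, accessible with $b$ bits. Our goal is a much shorter contraction
that is accessible with $b+O(t)$ bits. The operations of $G$ are called one at
a time, so we also omit their $b$ bits until the end.

After each move to the next or previous cut of $G$, we increment or decrement
$R$ modulo $2^T$. Thus at cut $y$ the register holds the \emph{address}
$(y+\varphi)\bmod 2^T$, where the \emph{phase} $\varphi$ is arbitrary. For
$0\le k\le T$, the \emph{$k$-posts} are the cuts whose address is divisible by
$2^k$, together with $0$ and $N$. The machine can tell whether it stands on a
$k$-post. A \emph{$k$-block} is the closed interval between two consecutive
$k$-posts. It has length $2^k$, except that the first and the last block may be
shorter. Of two consecutive $k$-posts, with $k<T$, at least one is a
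$(k+1)$-post.

\begin{lemma}\label{l:table}
There is a subroutine \SubTable\ that, started at the left end of a $k$-block,
decides whether a given pair is in the table of this block and returns to its
starting cut. It uses $O(t)$ bits.
\end{lemma}
\begin{proof}
Suppose that we can recognize the ends of an interval and that we know the size
$c$ of its table. Then we can decide membership in the table. We go through the
at most $4h^2$ pairs, and either skip a pair or confirm it by guessing a path
inside the interval, edge by edge. We abort unless exactly $c$ pairs are
confirmed. This takes $O(\lambda)$ bits besides those needed to recognize the
ends.

It therefore suffices to give a subroutine $\SubSize(k)$ that computes the size
of the table of a $k$-block. For $k=0$ we apply Lemma~\ref{l:is} to a single
slice. For $k>0$, let $k'=\max(k-t,0)$ and let $p_0<\cdots<p_m$ be the
$k'$-posts in the block, so that $m\le2^t$. We compute the numbers
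$c_i=|\Tab[p_0,p_i]|$ in turn. A call of $\SubSize(k')$ gives $c_1$. With the
head at $p_i$ and with $c_i$ known, we stop if $p_i$ is a $k$-post, and
otherwise proceed as follows.
\begin{enumerate}
\item Call $\SubSize(k')$ to obtain $|\Tab[p_i,p_{i+1}]|$.
\item Find $i$, by walking left to the $k$-post $p_0$ and counting $k'$-posts.
  With a second counter that follows the head, we can now recognize $p_0$,
  $p_i$ and $p_{i+1}$. So we can decide membership in $\Tab[p_0,p_i]$ and in
  $\Tab[p_i,p_{i+1}]$.
\item Compute $c_{i+1}$ by Lemmas~\ref{l:is} and~\ref{l:comp}, move to
  $p_{i+1}$, and erase the two counters.
\end{enumerate}
The number $i$ is not stored during the recursive call, so a suspended call
holds $O(\lambda)$ bits. The recursion has depth $O(r)$, and the active call
uses $O(t)$ bits. The total is $O(r\lambda+t)=O(t)$.
\end{proof}

We also need intervals whose ends are not posts. Their addresses are too long
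to be stored, so we store instructions for finding them. A \emph{zone} is a
union of at most eight consecutive $k$-blocks, where $k\le T-5$. Inside a zone
we keep count of its $k$-posts to the left of the head, so that we can always
walk back to its left end. A \emph{route} is a subroutine, together with an
argument of $O(\lambda)$ bits, that leads from the left end of the zone to a
particular cut in it.

\begin{lemma}\label{l:routes}
Given routes to two cuts $x,z$ of a zone, we can compute the sign and any bit
of $z-x$. If $x\le z$, we can also decide membership in $\Tab[x,z]$. This
requires $O(\lambda)$ additional bits while one of the given routes is running,
and $O(t)$ bits at other times.
\end{lemma}
\begin{proof}
A bit of the address of $x$ or $z$ is obtained by running the route, reading
the bit from $R$, and walking back. Bitwise subtraction gives any bit of
$(z-x)\bmod2^T$ with $O(\log T)$ bits of memory. This residue determines $z-x$,
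because $|z-x|\le2^{T-2}$.

For $0\le i\le k$, let $x_i$ be the first $i$-post at or after $x$, and $z_i$
the last $i$-post at or before $z$. List these cuts and the $k$-posts of the
zone. The list has $O(T)$ entries, and each of them has a route.

The interval $[x,z]$ is tiled by blocks with both ends on the list. Indeed, let
$i\le k$ be largest such that $[x,z]$ contains an $i$-post. Then
\[
x=x_0\le\cdots\le x_i\le z_i\le\cdots\le z_0=z .
\]
The cuts $x_j,x_{j+1}$ are equal or are consecutive $j$-posts, and likewise
$z_{j+1},z_j$. If $i<k$, then $x_i=z_i$, as otherwise there would be an
$(i+1)$-post in $[x,z]$. If $i=k$, then $x_i$ and $z_i$ are $k$-posts of the
zone.

Now form a graph on the vertices of the listed cuts, identifying equal cuts.
Its edges come from the tables of all blocks inside $[x,z]$ that have both ends
on the list. An edge is decided by comparisons of cuts and calls of \SubTable.
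The graph has $O(hT)$ vertices, so Lemmas~\ref{l:is} and~\ref{l:comp} give
$\Tab[x,z]$ with $O(\lambda)$ further bits.
\end{proof}

\section{Events and the subroutine \SubMarker}\label{s:marker}

In this section we select a sparse set of cuts that does not depend on the
phase. We then show how to find its points under any phase.

With an interval $[x,z]$, where $x<z$, we associate two kinds of \emph{tests}.
Each test is true or false at each cut $y\in[x,z]$.
\begin{itemize}
\item A \emph{turn test} is a pair $(u,v)$ of vertices on the same end of the
  interval. If they lie on $x$, it is true at $y$ when $u\to v$ in $G[x,y]$. If
  they lie on $z$, it is true at $y$ when $u\to v$ in $G[y,z]$.
\item A \emph{fork test} is a triple $(u,v,v')$ of vertices, each on $x$ or on
  $z$. It is true at $y$ when some vertex $w$ on $y$ satisfies $u\to w$,
  $w\to v$ and $w\to v'$ in $G[x,z]$.
\end{itemize}
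There are $\kappa=2h^2+8h^3$ tests, and each is monotone in $y$. For a fork
test this is because every vertex on the path from $u$ to $w$ can replace $w$.
A slice $y$, with $x<y\le z$, is an \emph{event} of $[x,z]$ if some test has
different values at $y-1$ and $y$. Thus an interval has at most $\kappa$
events, however long it is. Moreover, events pass to subintervals:

\begin{lemma}\label{l:her}
If $y$ is an event of $[x,z]$ and $x\le x'<y\le z'\le z$, then $y$ is an event
of $[x',z']$.
\end{lemma}
\begin{proof}
Consider a test that changes at slice $y$. By symmetry, assume that its first
vertex $u$ lies on $x$.

For a turn test $(u,v)$, there is a path from $u$ to $v$ in $G[x,y]$ but none
in $G[x,y-1]$. Split it at its visits to $x'$. Each piece lies in $G[x,x']$ or
joins two vertices of $x'$ in $G[x',y]$. Some piece of the second kind cannot
be replaced by a path in $G[x',y-1]$. Its ends form a turn test of $[x',z']$
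that changes at slice $y$.

A fork test $(u,v,v')$ must be true at $y-1$, with a witness $w$, and false at
$y$. So the path from $u$ to $w$ avoids cut $y$. Let $u_1$ be its last vertex
on $x'$. On the paths from $w$ to $v$ and to $v'$, let $v_1$ and $v_1'$ be the
first vertices that lie on $x'$ or $z'$. Then $w$ witnesses the fork test
$(u_1,v_1,v_1')$ of $[x',z']$ at $y-1$. A witness for this test at $y$ would
also be one for $(u,v,v')$, so there is none.
\end{proof}

Put $L_j=2^{jt}$. We define sets of cuts $C_0\supseteq C_1\supseteq\cdots
\supseteq C_r$, whose points are called \emph{markers}. The set $C_0$ contains
all cuts. Let $j\ge1$ and $L=L_j$. For $c\in C_{j-1}$, let $c^-<c<c^+$ be its
neighbors in $C_{j-1}$, a missing neighbor being infinitely far away. Let
$x(c)$ be the last point of $C_{j-1}$ in $[c-2L,c-L]$, and $z(c)$ the first one
in $[c+L,c+2L]$. We call $c$
\begin{itemize}
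\item \emph{exposed}, if $c-c^->L$ or $c^+-c>L$;
\item \emph{pivotal}, if it is not exposed, $x(c)$ and $z(c)$ exist, and some
  test of $[x(c),z(c)]$ has different values at $c^-$ and $c$.
\end{itemize}
The set $C_j$ consists of the exposed and the pivotal points. It contains $0$
and $N$. The definition does not mention addresses, so $C_j$ is independent of
the phase.

\begin{lemma}\label{l:sparse}
An interval $J$ of length at most $L_j$ contains at most $\kappa+2$ points of
$C_j$. For $j\ge1$, each of them is the first or the last point of
$C_{j-1}\cap J$, or is the first point of $C_{j-1}$ at or after an event of
$J$.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. For $j\ge1$, let $c\in C_j\cap J$ be neither first
nor last in $C_{j-1}\cap J$. Then $c^-,c^+\in J$, so $c$ is not exposed and
must be pivotal. Hence $[x(c),z(c)]$ has an event $y$ with $c^-<y\le c$. This
interval contains $J$, so $y$ is an event of $J$ by Lemma~\ref{l:her}.
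\end{proof}

\begin{lemma}\label{l:cover}
If $[y-3L_j,y+3L_j]\subseteq[0,N]$ and $y$ is an event of this interval, then
$C_j$ has a point at distance at most $2L_j$ from $y$.
\end{lemma}
\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $L=L_j$ and
$I=[y-2L,y+2L]$. By Lemma~\ref{l:her} and the induction hypothesis, $I$ contains
a point of $C_{j-1}$. We may assume that no point in $I$ is exposed. Then the
points of $C_{j-1}$ continue from this one in both directions, in steps of at
most $L$, until they leave $I$. So for each $p\in I$, the set $C_{j-1}$ meets
both $[p,p+L)$ and $(p-L,p]$.

Let $c$ be the first point of $C_{j-1}$ at or after $y$. Then
$c^-<y\le c<y+L$. As $c\pm L\in I$, the points $x(c)$ and $z(c)$ exist, and
they lie in $[y-3L,y+3L]$. By Lemma~\ref{l:her}, $y$ is an event of
$[x(c),z(c)]$. Tests are monotone, so one of them has different values at $c^-$
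and $c$. Thus $c$ is pivotal.
\end{proof}

A direct recursive implementation of the definition would hold a counter of $t$
bits at each of the $r$ levels, which is as much as a new register. We avoid
this by describing a marker through the test that gives rise to it.

\begin{lemma}\label{l:marker}
For $0\le j\le r$ there is a subroutine $\SubMarker(j,i)$ that, started at the
left end of a $jt$-block $J$, moves to the $i$th point of $C_j\cap J$, or
reports that there is none and stays. It uses $O(t)$ bits.
\end{lemma}
\begin{proof}
The subroutine will also report whether the head has moved, so that the caller
can walk back. The case $j=0$ is trivial. Let $j\ge1$ and $L=L_j$. We work in
the zone formed by $J$ and by two $jt$-blocks on each side, as far as they
exist. It contains all cuts within distance $2L$ of $J$. Its $(j-1)t$-blocks
will be called \emph{subblocks}. A \emph{guide} for a cut $p$ is a route to the
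left end of a subblock containing $p$.

A guide for $p$ yields $O(\kappa)$ routes to points of $C_{j-1}$, as follows.
Run the guide. Then either stay, or scan to the nearest subblock on the left or
on the right that meets $C_{j-1}$. Finally call $\SubMarker(j-1,i')$ for some
$i'\le\kappa+2$. The scan uses $\SubMarker(j-1,1)$ and needs no counter.
Choices that fail or would leave the zone are discarded. The destinations of
these routes include the first point of $C_{j-1}$ at or after $p$ and the last
one at or before $p$, whenever these lie in the zone.

\smallskip
\emph{Finding the candidates.} The two ends of $J$ have obvious guides. Each
event of $J$ has a guide whose argument is a test that changes there. This
guide evaluates the test at the successive $(j-1)t$-posts of $J$ and stops at
the subblock in which the value changes. The values are obtained by applying
Lemmas~\ref{l:is} and~\ref{l:comp} to the tables of the at most $2^t$ subblocks
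of $J$, which are supplied by \SubTable. The guide uses $O(t)$ bits,
\emph{does not call} \SubMarker, and erases its counters on arrival. By
Lemma~\ref{l:sparse} we obtain $O(\kappa^2)$ routes to points of $C_{j-1}$,
whose destinations include all of $C_j\cap J$.

\smallskip
\emph{Checking a candidate.} Consider one of these routes, leading to $c\in J$.
It gives guides for $c\pm1$. It also gives guides for $c\pm L$, when these are
cuts: start from a subblock containing $c$ and count off $2^t$ subblocks,
stopping at the first or last subblock of the strip if necessary. This count
does not call \SubMarker\ either, and its counter is erased on arrival. From
the four guides we get $O(\kappa)$ routes. By comparing distances with
Lemma~\ref{l:routes}, we select among them routes to $c^-$, $c^+$, $x(c)$ and
$z(c)$, or find that the point in question does not exist in the zone. This
decides whether $c$ is exposed.

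If $c$ is not exposed and $x(c),z(c)$ exist, then for $y\in\{c^-,c\}$ the
tables $\Tab[x(c),y]$ and $\Tab[y,z(c)]$ are available from
Lemma~\ref{l:routes}. They determine the values at $y$ of all tests of
$[x(c),z(c)]$, and Lemma~\ref{l:is} computes each value with $O(\lambda)$
further bits. This decides whether $c$ is pivotal.

\smallskip
By comparing the successful candidates with each other, we find the $i$th
smallest destination and run a route to it. Whenever $\SubMarker(j-1,\cdot)$ is
called, we hold only a constant number of tests, vertices, route arguments and
counters of $O(\lambda)$ bits. There are at most $r$ suspended calls, and the
active one uses $O(t)$ bits. The total is $O(r\lambda+t)=O(t)$.
\end{proof}

\section{Crossing the gaps between markers}\label{s:gap}

Consecutive points of $C_r$ can be arbitrarily far apart, so the table between
them may be beyond the reach of Lemma~\ref{l:routes}. We now show that a long
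gap has a simple structure.

A strip $H$ of width $h$ and length $m$ is \emph{quiet} if the following hold
for all $0\le i<k\le m$.
\begin{itemize}
\item[(Q1)] If $u,v$ lie on $k$ and $u\to v$ in $H[i,k]$, then $u\to v$ in
  $H[k-1,k]$. If $u,v$ lie on $i$ and $u\to v$ in $H[i,k]$, then $u\to v$ in
  $H[i,i+1]$.
\item[(Q2)] If $k\ge i+2$, each fork test of $[i,k]$ has the same value at
  $i+1$ and at $k-1$.
\end{itemize}

\begin{lemma}\label{l:quiet}
Let $y<y'$ be consecutive points of $C_r$. Suppose that the $(rt+2)$-posts
strictly between them are $e_{-1}<e_0<\cdots<e_{m+1}$, with $m\ge1$. Then the
strip $H$ with slices $\Tab[e_0,e_1],\ldots,\Tab[e_{m-1},e_m]$ is quiet.
\end{lemma}
\begin{proof}
Put $L=L_r$. These posts differ from $0$ and $N$, so they are spaced $4L$
apart. Let $-1\le i$ and $i+2\le k\le m+1$. Suppose that $[e_i,e_k]$ had an
event $g$ with $e_{i+1}<g\le e_{k-1}$. By Lemma~\ref{l:her}, $g$ would be an
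event of $[g-3L,g+3L]$. By Lemma~\ref{l:cover}, $C_r$ would have a point within
$2L$ of $g$, hence strictly between $y$ and $y'$. This is impossible.

So each test of $[e_i,e_k]$ has the same value at $e_{i+1}$ and $e_{k-1}$. By
Lemma~\ref{l:comp}, this gives (Q2). For $0\le i<k\le m$, the same fact applied
to the turn tests of $[e_{i-1},e_k]$ and $[e_i,e_{k+1}]$ gives (Q1).
\end{proof}

\begin{lemma}\label{l:cross}
Suppose that we can move between the cuts of a quiet strip $H$, recognize its
ends, and read its edges. Then we can decide membership in the table of the
whole strip with $O(\log h)$ additional bits.
\end{lemma}
\begin{proof}
If $m<2h$, apply Lemma~\ref{l:is}. Let $m\ge2h$. By (Q1), a pair of vertices on
the same end is decided inside one slice. By symmetry, it remains to decide
whether $u_0\to v$, for $u_0$ on cut $0$ and $v$ on cut $m$.

For a vertex $u$ on cut $i$ and for $k\ge i$, let $D_k(u)$ be the set of
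vertices on $k$ that are reachable from $u$ in $H[0,k]$. By (Q1), excursions to
the left of $i$ can be confined to one slice. So the same vertices are
reachable in $H[\max(i-1,0),k]$, and $D_k(u)$ can be examined locally. Splitting
a path at its first visit to cut $j$ gives
\begin{equation}\label{e:split}
D_k(u)=\bigcup_{w\in D_j(u)}D_k(w)\qquad(i\le j\le k).
\end{equation}
We use the following procedure.

\medskip
\begin{algorithm}[H]
\caption{$\SubCross(u_0,v)$}
\small\DontPrintSemicolon
\ForEach{$p_0\in D_h(u_0)$}{
  $p:=p_0$; $k:=h$\;
  \While{$k+2h\le m$}{
    find the least $p'\in D_{k+h}(p)$ with $D_{k+2h}(p')=D_{k+2h}(p)$\;
    \lIf{there is none}{go on to the next $p_0$}
    $p:=p'$; $k:=k+h$\;
  }
  \lIf{$v\in D_m(p)$}{\Return true}
}
\Return false\;
\end{algorithm}
\medskip

\noindent
The number $k$ is not stored, since it is the position of the head. Each
question about the sets $D$ concerns $O(h)$ cuts near the head, so
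Lemma~\ref{l:is} answers it with $O(\log h)$ bits. Every vertex $p$ is reachable
from $u_0$, so the answer true is always correct.

Conversely, suppose $v\in D_m(u_0)$. By~(\ref{e:split}) there are
$u_1,\ldots,u_h$ with $u_{i+1}\in D_{i+1}(u_i)$ and $v\in D_m(u_h)$. The sets
$D_h(u_0)\supseteq\cdots\supseteq D_h(u_h)$ are $h+1$ nonempty subsets of a set
of size $h$. So $D_h(u_i)=D_h(u_{i+1})$ for some $i<h$. By~(\ref{e:split}) we
may put
\[
A_k=D_k(u_i)=D_k(u_{i+1})\qquad(h\le k\le m).
\]
These sets are nonempty, $A_h\subseteq D_h(u_0)$, and $v\in A_m$.

We claim that, for $k>h$, any two vertices $w,w'\in A_k$ lie in $D_k(p)$ for a
single $p\in A_{k-1}$. Take a path from $u_i$ to $u_{i+1}$ in $H[0,i+1]$, and
let $u$ be its last vertex on cut $i$. In $H[i,k]$ we have $u\to u_{i+1}$, and
by (Q1) also $u_{i+1}\to w$ and $u_{i+1}\to w'$. So the fork test $(u,w,w')$ of
$[i,k]$ is true at $i+1$. By (Q2) it has a witness on cut $k-1$. This witness
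is reachable from $u_i$ in $H[0,k]$. The first vertex on cut $k-1$ of such a
path is the required $p$.

By the claim and~(\ref{e:split}), a subset of $A_k$ of size $a\ge1$ is covered
by the sets $D_k(p)$ of at most $\max(a-1,1)$ vertices $p\in A_{k-1}$. Applying
this $h$ times, we obtain
\begin{equation}\label{e:one}
\mbox{for }2h\le k\le m\mbox{ there is }p\in A_{k-h}\mbox{ with }D_k(p)=A_k .
\end{equation}
In particular, some choice of $p_0$ has $D_{2h}(p_0)=A_{2h}$. For this choice
the loop maintains $k+h\le m$ and $D_{k+h}(p)=A_{k+h}$. Indeed, if $k+2h\le m$,
this equality implies $D_{k+2h}(p)=A_{k+2h}$. So a suitable $p'$ exists
by~(\ref{e:one}), and any suitable $p'$ preserves the equality. When the loop
ends, $D_m(p)=A_m$, and the procedure returns true.
\end{proof}

We can now make the contraction accessible. It remains to see how to return to
a marker after leaving it, and how to restore the register.

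\begin{lemma}\label{l:contract}
If $G$ is accessible with $b$ bits, then $G/C_r$ is accessible with $b+O(t)$
bits. If $N>2^{rt}$, then $G/C_r$ has length at most $N/2^{rt/2}$.
\end{lemma}
\begin{proof}
For $N>2^{rt}$, Lemma~\ref{l:sparse} gives
$|C_r|\le(\kappa+2)\lceil N/2^{rt}\rceil\le2(\kappa+2)N/2^{rt}$. The bound on
the length follows from $2(\kappa+2)\le h^8\le2^{rt/2}$.

The tests for the first and last cut are those of $G$. Let the head be at
$y\in C_r$, with $y<N$, and let $y'$ be the next point of $C_r$. We take the
current content of $R$ as the address of $y$. Let $J$ and $J'$ be the
$rt$-blocks containing the slices $y+1$ and $y'$, respectively.

\smallskip
\emph{Returning to $y$.} Before leaving $y$, guess an integer $q\ge2$ of
$O(\lambda)$ bits and store $R\bmod q$. Visit all points of $C_r\cap J$ with
\SubMarker, and abort unless exactly one of their addresses has the stored
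residue. This gives the index of $y$ in $C_r\cap J$. Some guess succeeds. There
are at most $\kappa+1$ other points, and their addresses differ from that of
$y$ by nonzero integers of absolute value less than $2^T$. These differences
have fewer than $(\kappa+1)T$ prime factors in all, so one of the first
$(\kappa+1)T$ primes divides none of them.

If $y$ is not the last point of $C_r\cap J$, then $J'=J$ and $y'$ has the next
index. Otherwise $J'$ is the nearest block to the right of $J$ that meets
$C_r$, the point $y'$ is its first marker, and $J$ is the nearest such block to
the left of $J'$. Thus we can travel between $y$ and $y'$ as often as needed,
storing $O(\lambda)$ bits between calls of \SubMarker.

\smallskip
\emph{Reading an edge.} Consider the zone of four $(rt+2)$-blocks, or fewer at
the end of the strip, that begins with the block containing $J$. If it contains
$J'$, then Lemma~\ref{l:routes} gives $\Tab[y,y']$. Otherwise
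Lemma~\ref{l:quiet} applies. In its notation, $\Tab[y,e_0]$ and $\Tab[e_m,y']$
are given by Lemma~\ref{l:routes}, and $\Tab[e_0,e_m]$ by Lemma~\ref{l:cross}.
For the latter, we move along $H$ from post to post and read its edges with
\SubTable. A cut $e_i$ of $H$ is the first one exactly when the $(rt+2)$-block
ending at $e_{i-1}$ meets $C_r$, which \SubMarker\ decides. The last cut is
recognized symmetrically. The three tables are combined by Lemmas~\ref{l:is}
and~\ref{l:comp}. We finish at $y$, so $R$ has its initial value.

\smallskip
\emph{Moving.} Walking to $y'$ adds $d=(y'-y)\bmod2^T$ to $R$, so we first
subtract $d$. For $i=0,\ldots,T-1$, we do the following. Find the index of $y$
as above. Compute bit $i$ of $d$, by travelling between $y$ and $y'$ and
subtracting their addresses bit by bit. Return to $y$ and, if the bit is $1$,
subtract $2^i$ from $R$ modulo $2^T$.

Each subtraction changes the phase, and with it the posts and the blocks.
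However, $C_r$ does not depend on the phase, so $y'$ and $d$ are the same in
all rounds. After the last round we walk to $y'$ and arrive with the initial
value in $R$. A move to the left is symmetric.

\smallskip
Each operation uses $O(t)$ bits besides the $b$ bits for the operations of $G$.
\end{proof}

\section{Simulation by self-verifying automata}\label{s:aut}

Let $G_0$ be a strip of width $h$ and length $N$, accessible with $O(\lambda)$
bits. Apply Lemma~\ref{l:contract} $r$ times, always with the same register, to
obtain $G_1,\ldots,G_r$. Each of these strips is accessible with $O(rt)$ bits.

For $\ell=0,\ldots,r$, we walk along $G_\ell$ with a counter of $rt+1$ bits, to
test whether its length is at most $2^{rt}$. If it is, the cuts of $G_\ell$ can
be addressed by such counters. Then Lemma~\ref{l:is} decides reachability in
$G_\ell$ with $O(rt)$ further bits. If all the tests fail, then each
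contraction has divided the length by at least $2^{rt/2}$, and so
$N>2^{r^2t/2}=2^{8r^3\lambda}$.

The whole memory, now including $R$, is $O(rt)=O(r^2\lambda)$. All the
subroutines form one recursive program, in which $h$, $r$ and $\ell$ are
parameters. We have proved:

\begin{lemma}\label{l:main}
Given $h$, $r$, and a strip of width $h$ and length $N$ accessible with
$O(\lambda)$ bits, one fixed subroutine either decides reachability between
given vertices of the first cut, or reports that $r$ is too small. It uses
$O(r^2\lambda)$ bits in total. Which alternative occurs depends only on the
strip and on $r$, and the second one implies $N>2^{8r^3\lambda}$.
\end{lemma}

\begin{theorem}\label{t:aut}
For all $h\ge2$ and $r\ge1$, each $h$-state \twnfa\ has a self-verifying
simulator up to length $(hr)^{r^3}$ with $(hr)^{O(r^2)}$ states. The constant
in the exponent is absolute.
\end{theorem}
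\begin{proof}
Add one state $f$, which can be entered from each final state and which runs to
the left endmarker. On an input of length $n$, the configurations form a strip
of width $h+1$ and length $n+1$. Its cuts are the head positions. Slice $y$
contains the moves between the positions $y-1$ and $y$ and the stationary moves
at these positions. The strip is accessible with $O(\log h)$ bits, without any
use of $R$. The input is accepted exactly when $f$ is reachable from the
initial state, both taken on the first cut.

Apply Lemma~\ref{l:main}, keeping the memory in the finite control. This takes
$2^{O(r^2\lambda)}=(hr)^{O(r^2)}$ states. If $n\le(hr)^{r^3}$, then
$n+1\le2^{8r^3\lambda}$, so the subroutine gives an answer. On longer inputs
the simulator aborts if $r$ is reported to be too small.
\end{proof}

\begin{corollary}\label{c:aut}
For $n\ge h\ge2$, each $h$-state \twnfa\ has a self-verifying simulator up to
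length $n$ with
\[
2^{O\left((\log h+\log\log n)^{1/3}\log^{2/3}n\right)}
\]
states. For $n=2^h$ this is $2^{O(h^{2/3}\log^{1/3}h)}$.
\end{corollary}
\begin{proof}
Take the least $r$ with $(hr)^{r^3}\ge n$. Then $r^3\lambda=O(\log n)$, and so
$\lambda=O(\log h+\log\log n)$. Now use
$r^2\lambda=\lambda^{1/3}(r^3\lambda)^{2/3}$.
\end{proof}

\section{Complementation below logarithmic space}\label{s:space}

A Turing machine with $o(\log n)$ space knows neither $n$ nor its own space
bound, so it cannot choose $r$ as in Corollary~\ref{c:aut}. Instead, it raises
its parameters only after verifying that they are too small.

\begin{theorem}\label{t:space}
Let $s$ be any function with $\log\log n\le s(n)\le\log n$ for all large $n$.
The complement of each language in $\nspace(s)$ belongs to
$\nspace\bigl(s(n)^{1/3}\log^{2/3}n\bigr)$.
\end{theorem}
\begin{proof}
Let $M$ accept the language in space $O(s(n))$. For $\sigma\ge1$, consider the
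\twnfa\ whose states record the control state, the worktape content and the
worktape head of $M$, within $\sigma$ cells. Add two states that run to the
left endmarker. One is entered when $M$ accepts, and the other, the overflow
state, when $M$ tries to use more than $\sigma$ cells. Encode the states by
binary strings of length $\Theta(\sigma)$. As in Theorem~\ref{t:aut}, the input
determines a strip of width $h=2^{\Theta(\sigma)}$ and length $n+1$. A Turing
machine can access it in space $O(\sigma)$.

The new machine starts with $\sigma=1$. It runs the subroutine of
Lemma~\ref{l:main} for $r=1,2,\ldots$, until it learns whether the overflow
state is reachable. If so, it increases $\sigma$ and starts again with $r=1$.
If not, it decides with the same $r$ whether the accepting state is reachable,
and gives the opposite answer. Clearly it accepts the complement.

The subroutine never returns a wrong result. So all computations follow the
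same finite sequence of pairs $(\sigma,r)$, or an initial part of it. In this
sequence $\sigma=O(s(n))$, because $\sigma$ grows only when some computation of
$M$ exceeds it. We claim that also $r^3\lambda=O(\log n)$. For $r=1$ this holds
since $\lambda=O(\sigma)=O(\log n)$. A value $r\ge2$ is tried only if
\[
\log(n+1)>8(r-1)^3\lceil\log(h(r-1))\rceil ,
\]
which gives the claim. It follows that
$\lambda=O(\sigma+\log\log n)=O(s(n))$. Hence every computation uses space
\[
O(r^2\lambda)=O\bigl(\lambda^{1/3}(r^3\lambda)^{2/3}\bigr)
=O\bigl(s(n)^{1/3}\log^{2/3}n\bigr).\qedhere
\]
\end{proof}

\begin{corollary}\label{c:closed}
The classes $\nspace(o(\log n))$ and
$\bigcup_{0<\varepsilon<1}\nspace(\log^{1-\varepsilon}n)$ are closed under
complement.
\end{corollary}
\begin{proof}
If $s(n)=o(\log n)$, apply Theorem~\ref{t:space} to
$s'(n)=\max(s(n),\log\log n)$. The resulting bound is
$(s'(n)/\log n)^{1/3}\log n=o(\log n)$. For $s(n)=\log^{1-\varepsilon}n$, the
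bound is $\log^{1-\varepsilon/3}n$.
\end{proof}

\section{Concluding remarks}\label{s:concl}

We have shown that inductive counting can be carried out without enough memory
for one input position. The markers play the role that the endmarkers have
in~\cite{GGP11}: they are positions that the simulator can find again. Three
limits of the result should be pointed out.
\begin{itemize}
\item The space bound grows from $s$ to $s^{1/3}\log^{2/3}n$. We do not know
  whether this growth is necessary. For automata, some dependence on the input
  length is unavoidable in any subexponential bound, by~\cite{OAI26a}.
\item Our machines may run forever while guessing a path in
  Lemma~\ref{l:table}. So, unlike the simulation in~\cite{GGP11}, ours does not
  produce halting machines. For the same reason it does not identify
  $\nspace(o(\log n))$ with the corresponding class of universal machines,
  where infinite computations prevent acceptance.
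\item Whether nondeterminism is stronger than determinism in space $\log\log n$
  or $o(\log n)$ is not decided here. By Corollary~\ref{c:closed}, closure
  under complement cannot separate $\mathrm{DSPACE}(o(\log n))$ from
  $\nspace(o(\log n))$.
\end{itemize}
It would be interesting to determine the least space in which the complements
of all languages in $\nspace(\log\log n)$ can be accepted.

\end{document}
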